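\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\NH}{\mathsf{NH}}
\newcommand{\cH}{\mathcal H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sX}{\mathsf X}
\newcommand{\sO}{\mathsf O}
\newcommand{\HA}{\mathrm{HA}_\ell}
\newcommand{\ADO}{\mathrm{ADO}_\ell}
\newcommand{\PB}{\mathrm{PB}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}

\title[Knot homologies for the colored Alexander polynomials]{Knot homologies for the colored Alexander polynomials from categorified Verma modules}
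\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
For every $\ell\ge2$ we construct a finite-dimensional bigraded homology of knots whose Euler characteristic is the $\ell$th colored Alexander polynomial of Akutsu, Deguchi and Ohtsuki. The construction takes place in categorified tensor products of Verma modules for $\mathfrak{sl}_2$, curved by the $\ell$th power sum. After curving there are objects that serve as cups and caps, built from the Koszul complex of extended symmetric polynomials. The theory is defined over $\C$ for all knots and all $\ell$, prime or not, and it satisfies a K\"unneth formula.
\end{abstract}

\maketitle
\tableofcontents

The extended nilHecke algebra of Naisse and Vaz \cite{NV} brought Verma modules into higher representation theory. Appel, Egilmez, Hogancamp and Lauda \cite{AEHL} computed its center, the ring of extended symmetric polynomials. They identified this ring with a Koszul complex for the cohomology of a Grassmannian, and they pointed to its role in link homology. Categorified finite-dimensional representations are known to give knot homologies \cite{We}. It is natural to ask which knot homologies come from categorified Verma modules.

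The polynomials to be categorified have been known for a long time. At $q=\eta:=e^{\pi i/\ell}$, the Verma module of generic highest weight $\lambda$ has an $\ell$-dimensional submodule $V_\lambda$. The corresponding knot invariant is the \emph{colored Alexander polynomial} $\ADO(K;\lambda)$, a Laurent polynomial in $\eta^\lambda$ \cite{ADO}. For $\ell=2$ it is the Alexander polynomial. At $\lambda=\ell-1$ it is Kashaev's invariant, the subject of the volume conjecture \cite{MM}. The case $\ell=2$ is categorified by knot Floer homology \cite{OS1,Ra} and by $\mathfrak{gl}_0$ homology \cite{RW}. For $\ell\ge3$ we know of no earlier categorification.

This article constructs one for every $\ell$. To each oriented knot $K$ we assign a finite-dimensional bigraded vector space $\HA(K)$ with
\[
\sum_{i,j}\eta^{\,i+j\lambda}\dim\HA^{i,j}(K)=\ADO(K;\lambda),\qquad \HA(K\#K')\cong\HA(K)\otimes\HA(K').
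\]
The differential has degree $\ell$ in the first grading, and $\eta^\ell=-1$, so the sum is an Euler characteristic. The precise statement is Theorem~\ref{thm:main}.

Tensor products of Verma modules were categorified by Dupont and Naisse \cite{DN}, and their braiding by Guicardi \cite{Gu}. The obstacle to passing from braids to knots is that Verma modules have no duals. We remove it by working with matrix factorizations of the power sum $x_1^\ell+\dots+x_m^\ell$. The potential makes $\ell$ parallel strands contractible. A two-sided complex on $\ell-1$ strands, which we call an \emph{oval}, then categorifies the invariant vector in $V_\lambda\otimes V_\lambda^*$. The main step is Proposition~\ref{prop:slide}, which shows that the end of one oval can be slid round other ovals.

Several ingredients come from earlier work. The algebras, standard complexes and braiding bimodules are variants of Webster's \cite{We}; we prove what we need about them, since our parameters differ. The potential is Gepner's \cite{Ge}. The shape of the construction is guided by multi-pointed Heegaard diagrams, by the curved knot algebras of Ozsv\'ath and Szab\'o \cite{OS2}, and by the Floer theory of Aganagic, LePage and Rap\v c\'ak \cite{ALR}. Anghel \cite{An} expressed $\ADO$ as an intersection pairing in configuration spaces, and our complex should be thought of as a lift of such a pairing. The $p$-DG approach to roots of unity \cite{KQ,QRSW} is different: it needs prime order and positive characteristic, and it has been applied to colored Jones polynomials.

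We treat knots only, and we prove invariance of the isomorphism class of $\HA(K)$, without maps for cobordisms. We expect $\mathrm{HA}_2$ to be $\widehat{HFK}$, but this is not proved here.

\section{The nilHecke algebra}

\subsection{Notation}
Fix $\ell\ge2$ and put $k=\ell-1$. Modules are graded right modules, and $q^sM$ is $M$ with degrees raised by $s$. The nilHecke algebra $\NH_m$ is generated by dots $x_1,\dots,x_m$ of degree $2$ and crossings of degree $-2$. We use the following facts \cite{KLMS}.
\begin{itemize}
\item $\NH_m$ is a matrix algebra over its center $\Lambda_m=\C[e_1,\dots,e_m]$, the ring of symmetric polynomials.
\item The regular module $F^m$ is a sum of $[m]!$ copies of a self-dual projective $F^{(m)}$.
\item There are splitting and merging maps between $F^{(a+b)}$ and $F^{(a)}F^{(b)}$, both of degree $-ab$. On polynomials, splitting is the inclusion $\Lambda_{a+b}\subset\Lambda_a\otimes\Lambda_b$ and merging is a divided difference operator.
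\end{itemize}

\subsection{Factorizations}
Let $W$ be a central element of degree $2\ell$ in a graded algebra. A \emph{factorization} of $W$ is a finitely generated projective module $Y$, with an extra $\Z/2$-grading, and an odd endomorphism $d$ of degree $\ell$ such that $d^2=W$. We write $\Hom(Z,Y)$ for the homology of the complex of all module maps. The symbol $\simeq$ means a homotopy equivalence of degree zero, possibly after a change of parity. A bounded complex of projectives becomes a factorization of $0$ when its term in homological degree $-i$ is shifted by $q^{-i\ell}$.

We will often use the following observation.
\begin{itemize}
\item[$(*)$] Suppose that a module with $d^2=W$, not necessarily projective, has a finite filtration with contractible subquotients. Then $\Hom(Z,-)$ vanishes on it for every factorization $Z$. If it is itself a factorization, it is therefore contractible.
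\end{itemize}
This applies in particular to the total object of a bounded exact sequence.

\subsection{The potential}
Let $p_\ell=x_1^\ell+\dots+x_m^\ell\in\Lambda_m$. Its partial derivatives are $\partial p_\ell/\partial e_i=\pm\ell h_{\ell-i}$. Their Koszul complex is the DG-algebra $(\Lambda_m^{\mathsf{ext}},d_k)$ of \cite{AEHL}, with cohomology $H^*(Gr(m,k))$. This Grassmannian is empty for $m>k$ and is a point for $m=k$, which is reflected in the next lemma. If $\ell$ is even, let $z$ be a variable of degree $\ell$. If $\ell$ is odd, put $z=0$.

\begin{lemma}\label{lem:potential}\hfill
\begin{enumerate}[(i)]
\item Let $m\ge\ell$, and let $w$ be an element of a polynomial ring $\kk'$. Every factorization of $p_\ell+w$ over $\NH_m\otimes\kk'$ is contractible.
\item There is a factorization $S$ of $p_\ell+z^2$ over $\Lambda_k[z]$ with $\End(S)=\C$. All elements of positive degree act null-homotopically on it.
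\end{enumerate}
\end{lemma}

\begin{proof}
For (i), replace $\NH_m$ by $\Lambda_m$ and differentiate $d^2=p_\ell+w$ with respect to $e_\ell$. The result shows that $\pm\ell$ is null-homotopic.

For (ii), Newton's formula shows that each $e_ie_{\ell-i}$ occurs in $p_\ell$ with nonzero coefficient. Every monomial of $p_\ell$ other than $e_{\ell/2}^2$ is divisible by some $e_i$ with $i<\ell/2$. Collecting terms gives $p_\ell+z^2=\sum y_iy_i'$, where the $y_i$ and $y_i'$ are homogeneous free generators of $\Lambda_k[z]$. Let $S$ be the tensor product of the rank one factorizations $(y_i,y_i')$.
\end{proof}

\section{The tensor product algebras}

\subsection{The definition}
Take a finite set of \emph{red} labels. To each label $r$ attach a formal symbol $\lambda_r$ and a polynomial
\[
P_r(x)=U_{r,0}+U_{r,1}x+\dots+U_{r,k-1}x^{k-1}.
\]
For each $r$, the coefficients are either independent variables or all zero. Let $\kk$ be the polynomial ring they generate. Statements about the second case follow from the first by base change.

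Let $\cH$ be the KLR algebra over $\kk$ with $m$ black strands and one strand of each red label, with dots on red strands set to zero. Its parameters are $Q_{\mathrm{black},r}=P_r(x)$ and $Q_{r,s}=1$. Thus black strands satisfy the nilHecke relations, a double crossing of a black strand with $r$ equals $P_r(x)$, and red crossings are invertible. The braid relation has a correction term only when a red strand lies between two black ones.

The \emph{fine grading} takes values in $\Z\oplus\bigoplus_r\Z\lambda_r$. A crossing of a black strand with $r$ has degree $\lambda_r$, a red crossing has degree $0$, and $U_{r,i}$ has degree $2\lambda_r-2i$.

The algebra $\cH$ has the usual basis of permutation diagrams with dots \cite[Theorem 3.7]{Ro}. In particular it is free of finite rank over the central subring $\Lambda_m\otimes\kk$. For generic $P_r$ it acts faithfully on polynomials. In this action a black strand acts by $1$ when it crosses $r$ to the left, and by $P_r$ when it crosses to the right.

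For an ordering $w$ of the red labels, let $e_w$ be the sum of the idempotents with this ordering, and put $T_w=e_w\cH e_w$. A word in the letters $F^{(a)}$ and $v_r$ denotes a projective $T_w$-module, and diagrams are read upwards as morphisms between words. Induction along horizontal concatenation is exact, and is written $Y_1Y_2$. It applies to factorizations, and the potentials add. All our potentials have the form $p_\ell+w$, with $p_\ell$ taken in the black dots and $w$ in the base ring.

\subsection{Restriction}
Let $\sL^jY$ be the restriction of $Y$ to words that begin with $j$ black strands. It is a module over $\NH_j\otimes T_w$. Define $\sR^jY$ in the same way at the right end.

Cut the red labels into an initial and a final segment, and let $\Res$ be restriction to the corresponding subalgebra $T'\otimes T''$. Suppose that the labels of $Y_1$ lie in the initial segment. The basis theorem gives the \emph{Mackey filtration} of $\Res(Y_1Y_2)$, as in \cite[Proposition 2.18]{KL}. It is finite and natural. Its $i$th subquotient is induced from $\sR^iY_1\boxtimes\Res Y_2$, where the $i$ strands taken from $Y_1$ are placed at the left end of the $T''$-factor. Similarly, $\sL^1(Y_1Y_2)$ has a two-step filtration with subquotients $(\sL^1Y_1)Y_2$ and $Y_1(\sL^1Y_2)$. In particular, restriction preserves projectives.

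\begin{definition}
A factorization $Y$ is \emph{left null} if $\sL^1Y$ is contractible. It is \emph{left induced} if it is a summand of a factorization induced from $\NH_1\otimes T_w$. The right-handed notions are defined in the same way.
\end{definition}

By adjunction, $Y$ is left null if and only if $\Hom(Z,Y)=0$ for all left induced $Z$. In that case $\sL^jY$ is contractible for every $j\ge1$. Indeed, it is contractible over $\Lambda_j\otimes T_w$, and $\NH_j$ is a matrix algebra over $\Lambda_j$. A product of left null factorizations is left null.

\begin{lemma}\label{lem:kunneth}
Let $Y_1$ be right null, and let $Z_1$ have the same number of black strands as $Y_1$. Suppose that the red labels of $Z_1$ are those of $Y_1$ followed by a string $u$, possibly empty, of labels with $P_r=0$. Then
\[
\Hom(Z_1Z_2,Y_1Y_2)\cong\Hom(Z_1,Y_1u)\otimes_\C\Hom(uZ_2,Y_2).
\]
\end{lemma}

\begin{proof}
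The left side is $\Hom(Z_1\boxtimes Z_2,\Res(Y_1Y_2))$. The Mackey subquotients with $i>0$ are contractible. In the subquotient $i=0$, a count of black strands shows that all those of $Y_2$ lie to the right of the cut. This gives the right side.
\end{proof}

\subsection{Rungs}
Let $u$ be a nonempty string of red letters, and put $P=\prod_{r\in u}P_r$ and $\mu=\sum_{r\in u}\lambda_r$. For $a\ge0$ let
\[
X=\bigoplus_{j=0}^aX^j,\qquad X^j=F^{(j)}\,u\,F^{(a-j)}.
\]
The \emph{rung} $d_+\colon X^j\to X^{j-1}$ splits one strand from the left block, carries it across $u$, and merges it into the right block. The rung $d_-\colon X^j\to X^{j+1}$ does the opposite. Both have degree $\mu-a+1$.

Regard an element of $\Lambda_j\otimes\Lambda_{a-j}$ as a function of the set $I\subset\{1,\dots,a\}$ of variables in the left block. We fix signs so that the rungs act on polynomials by
\begin{equation}\label{eq:rungs}
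(d_-f)(I)=\sum_{i\in I}\frac{f(I\setminus i)}{\prod_{t\in I\setminus i}(x_i-x_t)},\qquad
(d_+f)(I)=\sum_{i\notin I}\frac{P(x_i)f(I\cup i)}{\prod_{t\notin I\cup i}(x_i-x_t)}.
\end{equation}
In a composite of two rungs, the terms that move two different variables cancel in pairs. Hence
\begin{equation}\label{eq:square}
d_\pm^2=0,\qquad d_+d_-+d_-d_+=\rho(P),\qquad\text{where }\ \rho(g):=\sum_{i=1}^a\frac{g(x_i)}{\prod_{t\ne i}(x_i-x_t)}.
\end{equation}
Let $\Delta_a(u)$ be the complex $(X,d_+)$, with $X^0$ unshifted and in homological degree $0$. Let $\nabla_a(u)$ be the complex $(X,d_-)$.

\begin{lemma}\label{lem:null}
$\Delta_a(u)$ is left null and $\nabla_a(u)$ is right null.
\end{lemma}

\begin{proof}
The module $\sL^1X^j$ has a submodule $A^j$, in which the leftmost strand ends in the left block, with quotient $B^j$. Both $A^j$ and $B^{j-1}$ are copies of $F\boxtimes F^{(j-1)}uF^{(a-j)}$. A merge followed by a split is a crossing plus lower Mackey terms. So $d_+$ induces an isomorphism $A^j\to B^{j-1}$. The subcomplexes $A^j\oplus\bigoplus_{i<j}\sL^1X^i$ therefore filter $\sL^1\Delta_a(u)$ with contractible subquotients. The second claim is the mirror image of the first.
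\end{proof}

\subsection{Braiding}
Put $B_{w,w'}=e_w\cH e_{w'}$. If $w'$ is obtained from $w$ by exchanging positions $i$ and $i+1$, let $\sigma_i=-\otimes^L B_{w,w'}$. Write $\widetilde Y=Y\otimes^Le_w\cH$, so that $\sigma_iY=\widetilde Ye_{w'}$. The functor $Y\mapsto\widetilde Y$ is fully faithful on perfect complexes.

Suppose that $Y$ has $m$ black strands. Pulling a red strand $s$ across all of $Y$ gives a map
\[
\psi\colon q^{m\lambda_s}\,\widetilde{v_sY}\longrightarrow\widetilde{Yv_s}.
\]
It is natural in $Y$, since the braid relations involved have no correction terms.

\begin{proposition}\label{prop:braid}\hfill
\begin{enumerate}[(i)]
\item $\sigma_i$ is an equivalence of perfect derived categories, and it commutes with concatenation on either side.
\item The product of the $\sigma_i$ along a reduced word from $w$ to $w''$ is $-\otimes^LB_{w,w''}$. In particular, the braid relations hold.
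\item $\sigma_1(\Delta_a(v_r)v_s)\cong q^{a\lambda_s}v_s\Delta_a(v_r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r,s$ be the labels in positions $i,i+1$, put $\Delta=\Delta_a(v_r)$, and let $G$ be the cone of $\psi\colon\widetilde{v_s\Delta}\to\widetilde{\Delta v_s}$. We omit shifts. We claim:
\begin{enumerate}[(a)]
\item $G$ is acyclic on every word in which $s$ precedes $r$;
\item $\Hom(G,\kappa)=0$ for every word $\kappa$ in which $r$ precedes $s$.
\end{enumerate}
On a word as in (a), the source and target of $\psi$ are both the value of $\Delta$ on that word with $v_s$ deleted. If the word begins with $F$, both are acyclic by Lemma~\ref{lem:null}. Otherwise it begins with $v_s$, and $\psi$ is an isomorphism. This proves (a) and (iii). Dualizing and turning diagrams upside down replaces $\Delta$ by $\nabla_a(v_r)$ and reverses $\psi$. So (b) is the mirror image of (a). Both claims persist for $Y_1GY_2$, because the value of a product on a word is filtered by shuffles.

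Consider the complexes $Z=Y_1\Delta v_sY_2$ and $Z'=Y_1v_s\Delta Y_2$, where $Y_1,Y_2$ are words. By induction on the number of black strands between $r$ and $s$, the $Z$ generate the perfect category of $T_w$, and the $Z'$ generate that of $T_{w'}$. By (a) we have $\sigma_iZ\cong Z'$. The map
\[
\Hom(\widetilde Z_1,\widetilde Z_2)\longrightarrow\Hom(\sigma_iZ_1,\sigma_iZ_2)\cong\Hom(\widetilde Z_1',\widetilde Z_2)
\]
is composition with $\psi$, so it is an isomorphism by (b). Hence $\sigma_i$ is an equivalence.

The counit $\widetilde{\sigma_iY}\to\widetilde Y$ equals $\psi$ on the generators. Its cone is therefore acyclic on all words in which $s$ precedes $r$, and remains so after concatenation. This gives the rest of (i). It also gives (ii) by induction on the length, because $s$ precedes $r$ in $w''$.
\end{proof}

These isomorphisms are induced by maps of bimodules over $\Lambda_m\otimes\kk$. By \cite{Ri}, the bimodule of $\sigma_i$ has an inverse in the derived category of such bimodules. So every braid gives a complex of bimodules, up to quasi-isomorphism. Represent it by a bounded complex whose terms are finitely generated projective as right modules. Tensoring with this complex sends factorizations to factorizations, and by $(*)$ the choice does not matter up to homotopy equivalence.

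Braids thus act on factorizations by equivalences that commute with concatenation. They preserve left induced objects, and so do their inverses. Hence they preserve left null objects. The same holds on the right.

\section{The knot homology}

\subsection{Ovals}
From now on each red label has type $\sX$ or $\sO$. For type $\sX$ we take $P_r=0$. For type $\sO$ we keep the variables $U_{r,i}$, and we also adjoin a copy of $z$ to the base ring.

Let $u=v_rv_s$ consist of one label of each type, and take $a=k$. Then $P=0$, so the rungs anticommute by \eqref{eq:square}. Give $X^j$ parity $j$ and shift it by $q^{j(\mu-2k)}$. Then $d_+$ has degree $\ell$, and $d_-$ has degree $\ell+\gamma$, where $\gamma=2(\mu-2k)$. For $c\in\C$ put
\[
C_c=C_c(u)=(X,\,d_++c\,d_-)\otimes_{\Lambda_k}S.
\]
This is a factorization of $p_\ell+z^2$. For $c=0$ it is finely graded. For $c\ne0$ it is graded once we impose $\lambda_r+\lambda_s=2k$, and we call it an \emph{oval} with \emph{holonomy} $c$. Rescaling the summands $X^j$ identifies $d_++cd_-$ with $cd_++d_-$.

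\subsubsection{Case $\ell=2$}
Here $X=(Fv_rv_s\rightleftarrows v_rv_sF)$. It depicts a closed curve around two punctures, cut into its left and right halves. For general $\ell$ the curve has thickness $\ell-1$.

\subsubsection{Perturbation}\label{sss:perturb}
By the basis theorem, the total $\lambda_r$-degree in the labels of type $\sX$ is bounded on every finitely generated module. The rung $d_+$ preserves this degree and $d_-$ raises it. We get finite filtrations whose associated graded objects have holonomy zero. So turning on a holonomy preserves contractibility, and it replaces a $\Hom$ space by a subquotient. This remains true after applying a braid.

By Lemma~\ref{lem:null}, $C_c$ is therefore left null for all $c$. Exchanging the roles of the rungs shows that $C_c$ is right null for $c\neq0$. Thus \emph{a product of ovals is both left null and right null}.

\begin{lemma}\label{lem:end}
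$\End(C_0)\cong\C[U]\otimes\bigoplus_{j=0}^kE^j$, where
\[
E^j=q^{j(k+j)+j\gamma}H^*(Gr(j,k)).
\]
\end{lemma}

\begin{proof}
The terms $X^j\otimes S$ with $j>0$ are left induced, so $\End(C_0)=\Hom(X^0\otimes S,C_0)$. The module $\Hom(X^0,X^j)$ is free of rank one over $\C[U]\otimes\Lambda_j\otimes\Lambda_{k-j}$. Its generator has degree
\[
-j(k-j)+j\mu+j(\mu-2k)=j(k+j)+j\gamma.
\]
The rung $d_+$ acts on it by zero, since $P=0$. Finally, $\Lambda_j\otimes\Lambda_{k-j}$ is free over $\Lambda_k$ with fiber $H^*(Gr(j,k))$, and $\End(S)=\C$.
\end{proof}

Up to grading, $\bigoplus_jE^j$ is the exterior factor of the ring of extended symmetric polynomials $\Lambda_k^{\mathsf{ext}}$.

\subsection{Main result}
Let $\beta$ lie in the pure braid group $\PB_{2n+1}$. Join the strands $(1,2),\dots,(2n-1,2n)$ by cups at the bottom, and $(2,3),\dots,(2n,2n+1)$ by caps at the top. The result is a long knot $\widehat\beta$, or equivalently an oriented knot.

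Give the odd strands type $\sX$ and $\lambda_r=\lambda$. Give the even strands type $\sO$ and $\lambda_r=2k-\lambda$. The grading now takes values in $\Z\oplus\Z\lambda$. We normalize the braid action by shifting $\sigma_i$ by $q^{-k\lambda_r}$ whenever it exchanges $r$ with a label of the same type.

\begin{definition}
Write $C_{r,s}$ for an oval on $v_rv_s$. Forgetting parity, set
\[
\HA(\beta)=q^{-nk\lambda}\Hom\bigl(v_1C_{2,3}\cdots C_{2n,2n+1},\ \beta(C_{1,2}\cdots C_{2n-1,2n}\,v_{2n+1})\bigr).
\]
Let $\HA^{i,j}$ be its component of degree $i+j\lambda$.
\end{definition}

This does not depend on the holonomies. Indeed, the fine grading gives an action of $(\C^\times)^{2n+1}$ on all the algebras and bimodules. Twisting by an element $t$ multiplies the holonomy of $C_{r,r+1}$ by $(t_rt_{r+1})^2$, and these $2n$ characters are independent.

\begin{theorem}\label{thm:main}\hfill
\begin{enumerate}[(i)]
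\item $\HA(\beta)$ is finite dimensional.
\item As a bigraded vector space, $\HA(\beta)$ depends only on the oriented knot $K=\widehat\beta$. Every knot arises in this way.
\item The unknot has homology $\C$, and $\HA(K\#K')\cong\HA(K)\otimes\HA(K')$.
\item $\sum_{i,j}\eta^{\,i+j\lambda}\dim\HA^{i,j}(K)=\ADO(K;\lambda)$.
\end{enumerate}
\end{theorem}

Parts (i)--(iii) are proved in Section~\ref{sec:inv}, and part (iv) in Section~\ref{sec:cat}.

\section{Invariance}\label{sec:inv}

Reflection in a vertical axis, with a sign on black crossings, is an isomorphism of $\cH$. It takes ovals to ovals and positive crossings to positive crossings. So every statement below has a mirror version.

\subsection{Passing a red strand}
No word in an oval has a black strand between its two red strands. On such words the red crossing is invertible and commutes with the rungs. Hence
\begin{equation}\label{eq:half}
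\sigma_1C_c(v_rv_s)\simeq C_c(v_sv_r).
\end{equation}

\begin{lemma}\label{lem:pass}
Let $A$ be a left null factorization with $m$ black strands. Let $\sigma$ be the positive braid that moves $s$ across $A$, taken without normalization. Then $\sigma(Av_s)\simeq q^{m\lambda_s}v_sA$.
\end{lemma}

\begin{proof}
Let $w'$ be the ordering with $s$ first. By Proposition~\ref{prop:braid}(ii), $\sigma(Av_s)$ is a projective replacement of $\widetilde{Av_s}\,e_{w'}$. So $\psi$ induces a map $q^{m\lambda_s}v_sA\to\sigma(Av_s)$. All variables $U_{r,i}$ have $\lambda$-degree $-2$. By the graded Nakayama lemma, it suffices to contract the cone modulo these variables. We may therefore assume that every $P_r$ is zero.

A black strand that crosses $s$ twice is then zero. So both $v_sA$ and $\widetilde{Av_s}\,e_{w'}$ are filtered by the number $j$ of black strands to the left of $s$. In each, the $j$th subquotient is $\sL^jA$, with black crossings of $s$ acting by zero. This is contractible for $j>0$. The map $\psi$ is an isomorphism on words with $j=0$, and is zero on the others. Now apply $(*)$.
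\end{proof}

\subsection{Sliding an oval}
Let $A$ be a product of $p\ge1$ ovals. Let $\tau$ be the positive braid in which the next red strand $r$ travels once round the strands of $A$. By Lemma~\ref{lem:pass} and its mirror, the unnormalized $\tau$ sends $Av_r$ to $q^{2pk\lambda_r}Av_r$. The strand $r$ makes $2p$ crossings with labels of its own type, so the normalization cancels this shift:
\begin{equation}\label{eq:loop}
\tau(Av_r)\simeq Av_r.
\end{equation}

\begin{proposition}\label{prop:slide}
Let $C_c=C_c(v_rv_s)$ with $c\ne0$. Then $\tau(AC_c)\simeq AC_{c'}$ for some $c'\ne0$.
\end{proposition}

\begin{proof}
Put $Y_c=AC_c$. We impose on the fine grading only the relations required by the ovals of $A$. Thus $\lambda_r$ and $\lambda_s$ remain independent, and $Y_0$ is graded. We compare $Y_0$ with $\tau Y_0$, and then deform.

\emph{Step 1: a vanishing statement.} Let $N=A(X^0\otimes S)\subset Y_0$. We claim that
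\begin{equation}\label{eq:vanish}
\Hom(Y_0/N,\tau^\epsilon Y_0)=0\qquad\text{for }\epsilon=0,\pm1.
\end{equation}
By \ref{sss:perturb} we may set the holonomies of $A$ to zero. The target is still left null. The source is now filtered by words
\[
F^{(j_1)}u_1F^{(k-j_1)}\cdots F^{(j_{p+1})}u_{p+1}F^{(k-j_{p+1})},\qquad j_{p+1}>0,
\]
each with a differential given by polynomials in the dots and the variables $z$. Let $t$ be the first index with $j_t>0$. If $t=1$, the subquotient is left induced. If $t>1$, there are $k+j_t\ge\ell$ adjacent black strands just before $u_t$. The subquotient is then a summand of an object induced from a factorization over $\NH_{k+j_t}\otimes\kk'$, where $\kk'$ contains the remaining dots. It is contractible by Lemma~\ref{lem:potential}(i). This proves \eqref{eq:vanish}.

\emph{Step 2: $\tau Y_0\simeq Y_0$.} Let $Y'$ be $Y_0$ or $\tau Y_0$. By \eqref{eq:vanish}, restriction gives isomorphisms
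\[
\Hom(Y_0,Y')\cong\Hom(N,Y'),\qquad\Hom(\tau Y_0,Y')\cong\Hom(\tau N,Y').
\]
The object $N$ is $Av_r$ concatenated with $v_sF^{(k)}\otimes S$. So $\tau N\simeq N$ by \eqref{eq:loop}. The Yoneda lemma now gives an equivalence $f_0\colon Y_0\to\tau Y_0$.

\emph{Step 3: a bound on $\End(Y_0)$.} We claim that, in degree $\ell+j\gamma$, the space $\End(Y_0)$ has dimension at most one for $j=1$, and is zero for $j\ge2$. Here $\gamma=2(\lambda_r+\lambda_s-2k)$.

By Lemma~\ref{lem:kunneth}, $\End(Y_0)$ is the tensor product of $\End(C_0)$ with the endomorphism spaces of the ovals of $A$. By \ref{sss:perturb}, each of the latter is a subquotient of the space in Lemma~\ref{lem:end}, with its own $\gamma$ set to zero.

Consider a monomial of degree $\ell+j\gamma$. It contains no variable $U$ of an oval of $A$, since each such oval retains a $\lambda$-grading that counts its variables. Comparing the coefficients of $\lambda_r$ and $\lambda_s$ shows that its last factor lies in $E^j$ and also contains no $U$. Its degree is therefore at least $j(k+j)+j\gamma$. Now $j(k+j)>\ell$ for $j\ge2$. For $j=1$ we have equality, and only the product of the lowest vectors attains it. This proves the claim.

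\emph{Step 4: deformation.} Let $\delta$ and $\delta'$ be the coefficients of $c$ in the differentials of $Y_c$ and $\tau Y_c$. We look for $b\in\C$ and a closed map
\[
f=\sum_jc^jf_j\colon Y_{bc}\longrightarrow\tau Y_c,\qquad\deg f_j=j\gamma.
\]
The equation at order $j$ is $[d,f_j]=bf_{j-1}\delta-\delta'f_{j-1}$. If the earlier equations hold, its right side is closed, of degree $\ell+j\gamma$. By Step 3 it is exact for $j\ge2$. For $j=1$, the classes of $f_0\delta$ and $\delta'f_0$ lie in a space of dimension at most one. If both are nonzero, there is a unique $b\ne0$ for which the equation can be solved. The sum defining $f$ is finite, and its cone is contractible, both by \ref{sss:perturb}. So $\tau Y_c\simeq Y_{bc}$.

Suppose instead that one of the two classes vanishes. The same procedure then gives $Y_c\simeq Y_0$ or $\tau Y_c\simeq Y_0$. For $c\ne0$ both $Y_c$ and $\tau Y_c$ are right null, so $Y_0$ is right null. But $N$ is right induced, so $\End(Y_0)=\Hom(N,Y_0)=0$. Then every $Y_c$ is contractible and there is nothing to prove.
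\end{proof}

\subsection{The Koszul complex and stabilization}
For $\beta\in\PB_{2n+1}$ and $\beta'\in\PB_{2n'+1}$, let $\beta\#\beta'\in\PB_{2n+2n'+1}$ be $\beta'$ on the last strands, followed by $\beta$ on the first strands. Its closure is $\widehat\beta\#\widehat{\beta'}$.

\begin{proposition}\label{prop:stab}
We have $\HA(\beta\#\beta')\cong\HA(\beta)\otimes\HA(\beta')$. The identity of $\PB_3$ has homology $\C$, in degree zero.
\end{proposition}

\begin{proof}
Write $C^n$ for a product of $n$ ovals. Moving $\beta$ to the source, the first space becomes a shift of
\[
\Hom\bigl(\beta^{-1}(vC^n)\,C^{n'},\ C^n\,\beta'(C^{n'}v)\bigr).
\]
Lemma~\ref{lem:kunneth} with $u=v_{2n+1}$ gives the first claim.

It remains to compute $\Hom(v_1C_{2,3},C_{1,2}v_3)$. Write the rungs of the source as $d_-+cd_+$, and filter by the $\lambda_3$-degree. In the associated graded complex only $d_-$ survives. The target is right null, and the source terms with $j<k$ are right induced. So only the term $j=k$ contributes. It lies in a single $\lambda_3$-degree, and the spectral sequence degenerates. We are left with
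\[
\Hom\bigl(v_1F^{(k)}v_2\otimes S,\ C_{1,2}\bigr).
\]

The module $M^j=\Hom(v_1F^{(k)}v_2,F^{(j)}v_1v_2F^{(k-j)})$ is $\C[U]\otimes\Lambda_j\otimes\Lambda_{k-j}$. An element $f$ acts on polynomials as multiplication by $f(I)\prod_{i\notin I}P_2(x_i)$. By \eqref{eq:rungs}, $d_+$ acts on $M^\bullet$ by multiples of $P_1$, hence by zero. The rung $d_-$ acts by the formula in \eqref{eq:rungs} with an extra factor $P_2(x_i)$.

The ring $\Lambda_1\otimes\Lambda_{k-1}$ is free over $\Lambda_k$, with basis $1,x,\dots,x^{k-1}$. Sending $g_1\wedge\dots\wedge g_j$ to $\det(g_t(x_i))_{i\in I}$, divided by the Vandermonde determinant, identifies its $j$th exterior power with $\Lambda_j\otimes\Lambda_{k-j}$. Under this identification, $d_-$ is exterior multiplication by $\pm P_2(x)$. So $M^\bullet$ is the Koszul complex of the regular sequence $U_{2,0},\dots,U_{2,k-1}$. It is homotopy equivalent over $\Lambda_k$ to one copy of $\Lambda_k$, generated by $1\in M^k$ in degree $k\lambda$. The required space is thus $q^{k\lambda}\End(S)=q^{k\lambda}\C$.
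\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
The space $\HA(\beta)$ is finitely generated over the ring generated by the variables $U$ and the rings $\Lambda_k[z]$ of the ovals. By Lemma~\ref{lem:potential}(ii), the positive degree elements of each $\Lambda_k[z]$ act by zero. It suffices to show that the variables $U$ also act by zero.

Take all holonomies equal to $1$, and let the $P_r$ with $r$ odd be generic again. The $\Hom$ complex deforms to a free module over the new variables, with an operator $D$. By \eqref{eq:square},
\[
D^2=\sum_{r\text{ odd}}\rho(P_rP_{r+1})-\sum_{r\text{ odd}}\rho(P_{r-1}P_r).
\]
The first sum runs over the ovals of the target and the second over those of the source. Differentiate with respect to $U_{r,i}$, and set the new variables to zero. We find that $\rho(x^iP_{r+1})-\rho(x^iP_{r-1})$ is null-homotopic, where the second term is absent for $r=1$.

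Modulo the positive degree part of $\Lambda_k$, the element $\rho(g)$ is the coefficient of $x^{k-1}$ in $g$. So on homology $U_{2,i}=0$ and $U_{r+1,i}=U_{r-1,i}$ for all $i$. Hence all the variables act by zero. \qed

\subsection{Proof of Theorem \ref{thm:main}(ii) and (iii)}
Let $\PB_\infty$ be the union of the groups $\PB_{2n+1}$, where straight strands are added on the right. Let $H^B$ be the subgroup generated by two kinds of braids, for $i$ odd. The first is the full twist of the strands $i,i+1$. The second carries a third strand $j$ once round the pair $i,i+1$, and is obtained from a standard pure braid generator by doubling a strand. Define $H^T$ in the same way with $i$ even.

\begin{theorem}[Mostovoy--Stanford {\cite[Theorem 1]{MS}}]
The map $\beta\mapsto\widehat\beta$ induces a bijection from $H^T\backslash\PB_\infty/H^B$ to the set of isotopy classes of oriented knots.
\end{theorem}

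By Proposition~\ref{prop:stab}, $\HA$ is well defined on $\PB_\infty$. It does not depend on holonomies. So we need only write the generators of $H^B$ in terms of braids that preserve $C^nv$ up to holonomy, and do the same for $H^T$ and $vC^n$. The two cases are alike, and we treat the first.

The full twists are covered by \eqref{eq:half}. Let $\tau_{i,j}$ carry the strand $j$ once round the strands $i,\dots,j-1$. For $j>i+1$, the generator of the second kind is a product of $\tau_{i,j}$ and $\tau_{i+2,j}^{-1}$, where $\tau_{j,j}=1$. So consider $\tau_{i,j}$, where $i$ is the left end of an oval.
\begin{itemize}
\item If $j$ is the open strand, apply \eqref{eq:loop}.
\item If $j$ is the left end of an oval, apply Proposition~\ref{prop:slide}.
\item If $j$ is the right end of an oval, then $\tau_{i,j}=\sigma_{j-1}\tau_{i,j-1}\sigma_{j-1}$. Apply \eqref{eq:half} and the previous case.
\end{itemize}
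The generators with $j<i$ are covered by the mirror statements. This proves (ii). Part (iii) is now Proposition~\ref{prop:stab}. \qed

\section{Categorification}\label{sec:cat}

We prove Theorem~\ref{thm:main}(iv). Write $\chi(\beta)$ for its left side.

\subsection{Verma modules}
Consider the classes of words in the Grothendieck groups of the algebras $T_w$, over the field of rational functions in $q$ and the $q^{\lambda_r}$. A word with $m$ black strands has weight $\nu=\sum\lambda_r-2m$. Put
\[
\ad(y)=yF-q^{\nu(y)}Fy,\qquad\text{so that}\qquad\ad(yy')=y\ad(y')+q^{\nu(y')}\ad(y)y'.
\]
The $q$-binomial theorem gives
\[
\frac{\ad^a(u)}{[a]!}=\sum_j(-1)^jq^{j(\mu-a+1)}F^{(j)}uF^{(a-j)}=[\Delta_a(u)].
\]

Give $U_q(\mathfrak{sl}_2)$ the coproduct $F\mapsto1\otimes F+F\otimes K$, $E\mapsto E\otimes1+K^{-1}\otimes E$. Map the tensor product of the Verma modules of highest weights $\lambda_r$ to the Grothendieck group by
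\[
F^{(a_1)}v_1\otimes F^{(a_2)}v_2\otimes\cdots\longmapsto[\Delta_{a_1}(v_1)][\Delta_{a_2}(v_2)]\cdots.
\]
By the formulas above, this map intertwines $F$ with $\ad$.

One of the two standard braidings, rescaled to fix $v_r\otimes v_s$, satisfies
\[
\check R(F^{(a)}v_r\otimes v_s)=q^{a\lambda_s}\,v_s\otimes F^{(a)}v_r.
\]
We use this braiding to define $\ADO$; the other choice gives the invariant of the mirror knot. By Proposition~\ref{prop:braid}, the unnormalized $\sigma_1$ satisfies the same formula and commutes with $\ad$. The vectors $F^b(F^{(a)}v_r\otimes v_s)$ span the tensor product. Hence $\sigma_1$ acts by $\check R$. Since braids commute with concatenation, every $\sigma_i$ acts by $\check R$ on the corresponding two factors.

The graded ranks over $\kk$ of the $\Hom$ spaces between words define a symmetric bilinear form $(\,,)$. Suppose that $y_2,y_2'$ are classes of left null complexes with the same red labels. The Mackey filtration gives
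\begin{equation}\label{eq:product}
(y_1y_2,y_1'y_2')=(y_1,y_1')(y_2,y_2').
\end{equation}
Indeed, the subquotients with $i>0$ pair to zero with $y_2$, and those that take a black strand from $y_2'$ to the left of the cut vanish.

\subsection{The root of unity}
In each $\lambda$-degree, the complex computing $\HA(\beta)$ is finitely generated over the product of the rings $\Lambda_k[z]$ of the source ovals. Their generators have degrees $2,4,\dots,2k$ and $\ell$. So the Hilbert series of this complex and of its boundaries have no pole at $q=\eta$. Since $1+\eta^\ell=0$, the value of the first series at $\eta$ is $\chi(\beta)$. The same regularity holds when the target is replaced by any projective module. We may therefore substitute $q^\ell=-1$ in the classes of the source and the target.

After this substitution, $[X]=\sum_jX^j$ becomes $\Omega=[\Delta_k(v_rv_s)]$, which corresponds to $F^{(k)}(v_r\otimes v_s)$. The variables $U,z$ and the factorizations $S$ contribute the $n$th power of a fixed factor. Apart from this factor and the grading shifts, we obtain
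\begin{equation}\label{eq:chi}
\chi(\beta)\doteq\bigl(v\,\Omega^n,\ \check R_\beta(\Omega^nv)\bigr)\big|_{q=\eta}.
\end{equation}

At $q=\eta$, the vectors $F^{(a)}v$ with $a<\ell$ span the simple module $V_\lambda$, whose dual is $V_{2k-\lambda}$. The braiding preserves tensor products of these modules. We identify the cups and caps in \eqref{eq:chi}.

The vector $F^{(k)}(v\otimes v)\in V_\lambda\otimes V_{2k-\lambda}$ is nonzero and has weight zero. It is killed by $E$ and $F$ because $[\ell]=0$. So it is a multiple of the coevaluation.

By \eqref{eq:product}, pairing with $v\,\Omega^n$ is the functional $v^*\otimes\varphi^{\otimes n}$. Here $v^*$ is the coefficient of the highest weight vector, and $\varphi=(\Omega,-)$. The complex $(X,d_++d_-)$ is left and right null by \ref{sss:perturb}. Hence $(\Omega,Fy)$ and $(\Omega,yF)$ vanish at $\eta$, and $\varphi$ kills the image of $F$. In $V_{2k-\lambda}\otimes V_\lambda$, the operator $F$ maps the $k$-dimensional space of weight $2$ injectively into the $\ell$-dimensional space of weight $0$. So such a functional is unique up to a scalar, and $\varphi$ is a multiple of the evaluation.

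Thus \eqref{eq:chi} is a multiple of the scalar by which the long knot $\widehat\beta$ acts on $V_\lambda$. Once the framing is corrected, that scalar is by definition $\ADO(\widehat\beta;\lambda)$, normalized to be $1$ on the unknot. Therefore
\[
\chi(\beta)=\kappa_n\,\xi(\beta)\,\ADO(\widehat\beta;\lambda).
\]
Here $\kappa_n$ does not depend on $\beta$. The factor $\xi$ is a character of $\PB_{2n+1}$, which collects the rescaling of $\check R$, our grading shifts and the framing correction.

Both $\chi$ and $\ADO$ equal $1$ on any braid whose closure is the unknot. The identity braid gives $\kappa_n=1$, and it follows that $\xi$ is trivial on the generators of $H^T$ and $H^B$. In terms of the standard pure braid generators, these have classes $A_{i,i+1}$ and $A_{i,j}+A_{i+1,j}$ in the abelianization of $\PB_{2n+1}$. Those classes generate it, so $\xi=1$. This completes the proof of Theorem~\ref{thm:main}. \qed

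\end{document}
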